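\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\con}{\mathrm{con}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\PaB}{\mathrm{PaB}}
\newcommand{\FM}{\mathrm{FM}}
\DeclareMathOperator*{\colim}{colim}

\title{On Little Discs, Topological Embeddings and the Grothendieck--Teichm\"uller Group}
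\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We realize the $p$-adic symmetries of the little discs operads by topological embeddings of vector bundles over the classifying space of a finite $p$-group. This gives (1) a geometric model for the space of operad maps $E_m\to (E_t)^\wedge_p$ in every codimension, and in particular for $\Aut((E_t)^\wedge_p)$, (2) an identification of the pro-$p$ Grothendieck--Teichm\"uller group, with its product and topology, with the isotopy classes of embeddings of the trivial plane bundle into a fixed vector bundle over $B\Z/p$, and (3) an analogue for embeddings of the unstable Adams conjecture for line bundles.
\end{abstract}

\section*{Introduction}

Deligne's conjecture traces the operations on Hochschild cochains back to a geometric source, the little discs operad $E_2$. Kaufmann \cite{K} made this source completely explicit, over the integers, by means of the cells of spineless cacti. Every such solution can be twisted by the homotopy automorphisms of the chain operad, and this is how the Grothendieck--Teichm\"uller group enters deformation theory \cite{Ko}. These symmetries, however, do not seem to have a geometric source of their own. They appear only after the operad has been completed, and they are constructed from Galois theory or from associators. Homeomorphisms of the plane account for just two of them, the identity and complex conjugation.

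We show that at each prime all of these symmetries are induced by topological embeddings. The plane has to be allowed to move into a few extra directions, in a family parametrized by an infinite lens space.

For the prime $2$ the statement is elementary. Fix $k\geq 3$ and consider the continuous maps
\[
 h=(h_0,h_1):S^\infty\times\R^2\longrightarrow\R^2\times\R^k,\qquad
 h_0(-s,x)=h_0(s,x),\quad h_1(-s,x)=-h_1(s,x),
\]
for which the $h(s,-)$ form a locally flat family of embeddings. Then the isotopy classes of such maps are the elements of Drinfeld's pro-$2$ Grothendieck--Teichm\"uller group. No braids, operads or completions occur in the definition of this set.

In general let $G$ be a finite $p$-group and $W$ a real representation with $W^G=0$. Write $\Emb_{BG}(\R^m,\R^t\oplus W)$ for the space of fibrewise locally flat embeddings between the associated bundles over $BG$.

\medskip\noindent{\bf Theorem \ref{gtthm}} {\it If $\dim W\geq3$, then $\pi_0\Emb_{BG}(\R^2,\R^2\oplus W)\cong\GT_p$. Composition of embeddings corresponds to the group law, and the $p$-adic degree of the Gauss map corresponds to the cyclotomic character. Exactly two classes contain smooth embeddings.}
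\medskip

In particular every element of $\Gal(\overline\Q/\Q)$ determines an isotopy class of embeddings. Galois symmetry was brought into geometric topology by Sullivan \cite{Su}, whose actions on stable bundles and on manifold structures factor through the abelianized Galois group. The symmetry found here is far from abelian. It can be seen already on finite-dimensional manifolds.

\medskip\noindent{\bf Theorem \ref{lensthm}} {\it The profinite topology of $\GT_p$ is the topology defined by restricting embeddings to the finite skeleta of $BG$.}
\medskip

Both results come from a comparison which holds in all dimensions. We state it here in its simplest form.

\medskip\noindent{\bf Theorem \ref{compthm}} {\it Let $n=t+\dim W\geq\max(5,2m+1)$. There is a natural map
\[
 \Emb_{BG}(\R^m,\R^t\oplus W)\longrightarrow\Map(E_m,(E_t)^\wedge_p)
\]
whose homotopy fibres are $(n-m-2)$-connected and $\F_p$-acyclic.}
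\medskip

Nothing is assumed here about $t-m$. Operad maps $E_m\to E_t$ are known to describe embeddings when $t-m\geq3$, by the work of Dwyer--Hess \cite{DH}, Turchin \cite{Tu} and Boavida de Brito--Weiss \cite{BW}. In codimension zero this description fails: Krannich and Kupers \cite{KK1} showed that $\Top(t)\to\Aut(E_t)$ is not an equivalence in high dimensions. Our theorem supplies a replacement at each prime.

\medskip\noindent{\bf Theorem \ref{autthm}} {\it For every $t\geq1$ and $W\neq0$,
$\ \Aut((E_t)^\wedge_p)\simeq\colim_j\Emb_{BG}(\R^t,\R^t\oplus W^{\oplus j})$.}
\medskip

A version with parameters solves an existence problem whose statement involves only characteristic classes.

\medskip\noindent{\bf Theorem \ref{adamsthm}} {\it Let $L,L'$ be complex line bundles over a connected $d$-dimensional complex $B$, and let $\dim W\geq\max(3,d+1)$. Over $B\times BG$ the bundle $L$ embeds topologically in $L'\oplus W$ if and only if $c_1(L')=\lambda c_1(L)$ in $H^2(B;\Z_p)$ for a $p$-adic unit $\lambda$. A linear embedding forces $c_1(L')=\pm c_1(L)$.}
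\medskip

The proofs use several deep theorems of other authors, which we quote where they are needed. These are the comparison of topological Stiefel manifolds with operadic mapping spaces \cite{BW}, the arity tower of G\"oppl--Weiss \cite{GW}, and the generalized Sullivan conjecture \cite{Mi,Ca,La,DMN}. The description of $\GT$ by homotopy automorphisms is due to Fresse \cite{Fr} and Horel \cite{H1,H2}. The idea of studying bundles over $BG$ through the Sullivan conjecture is that of Dwyer--Zabrodsky \cite{DZ}, who treated compact structure groups. A topological Stiefel manifold is not a finite $G$-complex, so their argument does not apply to it. Our contribution is to apply the Sullivan conjecture to the operad, one arity at a time, and to show that the completion which this requires does not change the set of isotopy classes. To our knowledge the five theorems above are new.

\subsection*{Plan of the paper}

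Section \ref{secop} recalls how embeddings of Euclidean spaces induce maps of little discs operads.

Section \ref{seccomp} measures the effect on the operadic mapping space of completing the target.

Section \ref{secBG} contains the comparison theorem and the model for the automorphisms of $(E_t)^\wedge_p$.

Section \ref{secGT} specializes to the plane, first over $BG$ and then over its skeleta.

Section \ref{secAdams} treats line bundles, and Section \ref{secfurther} discusses what remains open. Two lemmas of obstruction theory are proved in the Appendix.

\section*{Notation}

Throughout, $p$ is a prime, $G$ is a finite $p$-group, and $W$ is a finite-dimensional orthogonal representation of $G$ with $W^G=0$. A representation and its associated bundle over $BG$ are denoted by the same letter, as are the pullbacks of this bundle. We choose $BG$ with finite skeleta $B_r$. For $G=\Z/p$ the odd skeleta can be taken to be lens spaces. The integers $m$ and $t$ are positive.

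All limits, colimits, fibres and mapping spaces are derived. The space of sections of a fibration over $Z$ with fibres $Y_z$ is written $\Gamma(Z;Y_z)$, so that $\Gamma(BG;Y)=Y^{hG}$. A space is $(-1)$-connected if it is not empty. The Bousfield--Kan $\F_p$-completion \cite{BK} of $Y$ is $Y^\wedge$, and the pro-$p$ completion of a group $\pi$ is $\pi^{(p)}$.

We call a space \emph{$p$-invertible} if it is simply connected and its homotopy groups are $\Z[1/p]$-modules. Such a space is $\F_p$-acyclic. For a CW pair we write $\mathrm{cd}(Z,A)\leq d$ if $H^s(Z,A;M)=0$ for all $s>d$ and all local systems $M$ of $\Z[1/p]$-modules. By the transfer, $\mathrm{cd}(B)\leq d$ implies $\mathrm{cd}(B\times BG)\leq d$.

We use Serre's theorem that a subgroup of finite index in a finitely generated pro-$p$ group is open \cite[Theorem 1.17]{DDMS}. Thus every homomorphism from such a group to a profinite group is continuous.

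\section{Operads and embeddings}\label{secop}

\subsection{Reduced operads}\label{reduced}

An operad $P$ in spaces is \emph{reduced} if $P(0)$ and $P(1)$ are contractible. The little discs operads $E_n$ are reduced, and $E_n(k)$ is equivalent to the ordered configuration space $\Conf_k(\R^n)$.

We work in the $\infty$-category of reduced operads. Its objects can be modelled by diagrams of spaces indexed by trees, where the value $P_\tau$ at a tree $\tau$ is the product of the spaces of operations at its vertices; see \cite[\S7]{BW} and \cite{GW}. This has three consequences.
\begin{enumerate}
\item Limits are formed in each arity separately.
\item $\Map(P,Q)$ is a limit of spaces of the form $\Map(P_\tau,Q_{\tau'})$, naturally in $P$ and $Q$.
\item Since completion preserves finite products \cite[I.7.2]{BK}, there is a natural map of reduced operads $P\to P^\wedge$ with $P^\wedge(k)=P(k)^\wedge$.
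\end{enumerate}

\subsection{Spaces of embeddings}

For real vector spaces $U$ and $V$, let $\Emb(U,V)$ be the simplicial set whose $j$-simplices are the locally flat families of topological embeddings $\Delta^j\times U\to\Delta^j\times V$ over $\Delta^j$. The space $\Emb(\R^m,\R^n)$ is the topological Stiefel manifold $\Top(n)/\Top(n,m)$; see \cite{Ls} and \cite[Lemma 5.43]{KK2}. If $n\geq5$ and $n-m\geq3$, it is $(n-m-1)$-connected, like the linear Stiefel manifold \cite{Ls,Mil}.

\begin{df}
For vector bundles $U$ and $V$ over $Z$ we put
\[
 \Emb_Z(U,V):=\Gamma(Z;\Emb(U_z,V_z)).
\]
Its points are called \emph{embeddings} of $U$ in $V$ over $Z$, and its components are called \emph{isotopy classes}.
\end{df}

So if $Z$ is triangulated, an embedding is a fibre preserving map $U\to V$ which is a locally flat family of embeddings over each simplex. By differentiating along the zero section, a fibrewise smooth embedding is isotopic to a linear isometric one.

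\subsection{The operad of a Euclidean space}

A manifold $M$ has a configuration category $\con(M)$. This is a Segal space over the category of finite sets, whose space of objects over $\{1,\dots,k\}$ is $\Conf_k(M)$. In the particle model \cite[\S3]{BW} it is a simplicial functor with respect to injective continuous maps. A reduced operad $P$ also defines, functorially, a Segal space over finite sets, with spaces of objects $P(k)$. For $P=E_n$ this Segal space is equivalent to $\con(\R^n)$.

\begin{thm}[{\cite[Theorems 1.2 and 1.6]{BW}}]\label{bw}
This functor induces equivalences
\[
 \Map(E_m,E_n)\simeq\Map_{\mathrm{Fin}}(\con(\R^m),\con(\R^n)).
\]
If $n\geq5$ and $n-m\geq3$, the resulting map $\Emb(\R^m,\R^n)\to\Map(E_m,E_n)$ is an isomorphism on $\pi_j$ for $j>m$.
\end{thm}

By the first statement, $\con$ lifts to a functor
\[
 V\longmapsto\bE(V)
\]
from the $\infty$-category of vector spaces and topological embeddings to that of reduced operads. It satisfies $\bE(\R^n)\simeq E_n$, and $\bE(V)(k)\simeq\Conf_k(V)$ naturally in $V$.

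\begin{cor}\label{stiefel}
If $n\geq\max(5,2m+1)$, then $\bE:\Emb(\R^m,\R^n)\to\Map(E_m,E_n)$ is an equivalence.
\end{cor}

\begin{proof}
The hypothesis implies $n-m\geq3$. The source is $(n-m-1)$-connected, and so is the target, by \cite{GW} or Proposition \ref{fracture}(a) below. As $n-m-1\geq m$, Theorem \ref{bw} covers all the homotopy groups which can be nonzero.
\end{proof}

\section{Completing the target}\label{seccomp}

In this section $n-m\geq3$. We compare maps into $E_n$ with maps into $E_n^\wedge$.

\subsection{The arity tower}

For a reduced operad $Q$, inserting constants gives forgetful maps $Q(S)\to Q(S')$ for finite sets $S'\subset S$. The \emph{coboundary} is
\[
 M_kQ:=\lim_{S\subsetneq\{1,\dots,k\}}Q(S).
\]
Let $\FM_m(k)$ be the Fulton--MacPherson model of $E_m(k)$. For $k\geq2$ it is a compact manifold with corners of dimension $m(k-1)-1$, with a free action of the symmetric group $\Sigma_k$.

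\begin{thm}[\cite{GW}]\label{tower}
Naturally in $Q$, the space $\Map(E_m,Q)$ is the limit of a tower of spaces $\Map_{\leq k}(E_m,Q)$ whose first stage is contractible. A point of $\Map_{\leq k-1}(E_m,Q)$ determines a $\Sigma_k$-equivariant square
\[
\begin{CD}
\partial\FM_m(k) @>>> Q(k)\\
@VVV @VVV\\
\FM_m(k) @>>> M_kQ,
\end{CD}
\]
and the fibre of $\Map_{\leq k}(E_m,Q)$ over that point is the space of equivariant diagonal fillers of the square.
\end{thm}

Let $T_k$ be the fibre of $E_n(k)\to M_kE_n$. We need the standard estimate that
\begin{equation}\label{cube}
 T_k\text{ is }(k-1)(n-2)\text{-connected};
\end{equation}
see \cite[\S6.2]{MV} or \cite{GW}. The space $T_1$ is contractible.

\subsection{Completion and coboundaries}

\begin{lem}\label{fibrecomp}
If $Y$ is $c$-connected and of finite type, with $c\geq2$, then the fibre of $Y\to Y^\wedge$ is $(c-1)$-connected and $p$-invertible.
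\end{lem}

\begin{proof}
We have $\pi_iY^\wedge=\pi_iY\otimes\Z_p$. For a finitely generated abelian group $A$, the kernel of $A\to A\otimes\Z_p$ is finite of order prime to $p$, and the cokernel is a sum of copies of $\Z_p/\Z$. Both are $\Z[1/p]$-modules. Now use the long exact sequence.
\end{proof}

\begin{lem}\label{cobound}
The spaces $M_kE_n$ and $T_k$ are simply connected and of finite type. The map $(M_kE_n)^\wedge\to M_k(E_n^\wedge)$ is an equivalence, and the fibre of $E_n^\wedge(k)\to M_k(E_n^\wedge)$ is $T_k^\wedge$.
\end{lem}

\begin{proof}
Put $Q=E_n$. For a nonempty finite family $\mathcal K$ of finite sets which is closed under passing to subsets, let $Q_{\mathcal K}=\lim_{S\in\mathcal K}Q(S)$. We prove by induction on the size of $\mathcal K$ that $Q_{\mathcal K}$ is simply connected of finite type, and that $(Q_{\mathcal K})^\wedge\to(Q^\wedge)_{\mathcal K}$ is an equivalence. This is clear for $\mathcal K=\{\emptyset\}$.

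Otherwise choose a maximal member $S$. Let $\mathcal K'=\mathcal K\setminus\{S\}$, and let $\partial S$ be the family of proper subsets of $S$. Then
\[
 Q_{\mathcal K}\simeq Q_{\mathcal K'}\times_{Q_{\partial S}}Q(S),
\]
and likewise for $Q^\wedge$. The induction hypothesis applies to $\mathcal K'$ and to $\partial S$. The fibre $T_{|S|}$ of $Q(S)\to Q_{\partial S}$ is simply connected by \eqref{cube}, and it is of finite type because the base and the total space are. It is also the fibre of $Q_{\mathcal K}\to Q_{\mathcal K'}$, so $Q_{\mathcal K}$ is simply connected of finite type.

Completion preserves fibre sequences of simply connected spaces \cite[II.4.8]{BK}. Hence $Q^\wedge(S)\to(Q^\wedge)_{\partial S}$ has fibre $T_{|S|}^\wedge$. Therefore $(Q_{\mathcal K})^\wedge\to(Q^\wedge)_{\mathcal K}$ is a map of fibrations which is an equivalence on the base and on the fibre. This completes the induction and proves all the assertions.
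\end{proof}

\subsection{The estimate}

\begin{prop}\label{fracture}
Let $n-m\geq3$.
\begin{itemize}
\item[(a)] $\Map(E_m,E_n)$ is $(n-m-1)$-connected and of finite type.
\item[(b)] Every fibre of $\Map(E_m,E_n)\to\Map(E_m,E_n^\wedge)$ is $(n-m-2)$-connected and $p$-invertible.
\end{itemize}
\end{prop}

\begin{proof}
Let $(Z_k,A_k)=(\FM_m(k),\partial\FM_m(k))/\Sigma_k$. This is a finite CW pair of dimension $m(k-1)-1$.

Part (a) is the estimate of \cite{GW}. The $k$-th layer of the tower is a space of sections over $Z_k$, prescribed on $A_k$, with fibre $T_k$. It is thus of finite type and $((k-1)(n-m-2)+1)$-connected. This number equals $n-m-1$ for $k=2$ and tends to infinity with $k$.

For (b), fix $\varphi:E_m\to E_n^\wedge$. Let $\Lambda_k$ be the fibre of $\Map_{\leq k}(E_m,E_n)\to\Map_{\leq k}(E_m,E_n^\wedge)$ over the image of $\varphi$. The space to be studied is $\lim_k\Lambda_k$, and $\Lambda_1$ is contractible.

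By the naturality in Theorem \ref{tower}, a fibre of $\Lambda_k\to\Lambda_{k-1}$ is a fibre of the map from the space of fillers for $E_n$ to the space of fillers for $E_n^\wedge$. In other words it is the space of equivariant fillers of a square
\[
\begin{CD}
\partial\FM_m(k) @>>> E_n(k)\\
@VVV @VVV\\
\FM_m(k) @>>> M_kE_n\times_{M_k(E_n^\wedge)}E_n^\wedge(k).
\end{CD}
\]
The right hand arrow is a map over $M_kE_n$. By Lemma \ref{cobound} it induces the completion $T_k\to T_k^\wedge$ on fibres. By \eqref{cube} and Lemma \ref{fibrecomp}, its own fibres are therefore $p$-invertible and $((k-1)(n-2)-1)$-connected.

Now apply Lemma \ref{sections} to the pair $(Z_k,A_k)$. It shows that the fibres of $\Lambda_k\to\Lambda_{k-1}$ are $p$-invertible, with connectivity at least
\[
 \big((k-1)(n-2)-1\big)-\big(m(k-1)-1\big)=(k-1)(n-m-2)\geq1.
\]
By induction each $\Lambda_k$ is $p$-invertible and $(n-m-2)$-connected. The connectivity of the layers tends to infinity, so each homotopy group of the tower is eventually constant. Hence the limit has the same two properties.
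\end{proof}

\section{Embeddings over the classifying space of a $p$-group}\label{secBG}

\subsection{Homotopy fixed points of the little discs}

We recall the generalized Sullivan conjecture. It needs no hypothesis on the fundamental group of the fixed set, which is essential for us.

\begin{thm}[\cite{Mi,Ca,La,DMN}]\label{sullivan}
For a finite $G$-CW complex $Y$, the natural map $(Y^G)^\wedge\to(Y^\wedge)^{hG}$ is an equivalence.
\end{thm}

\begin{prop}\label{fixed}
For a vector space $T$ with trivial $G$-action, the inclusion $T\subset T\oplus W$ induces an equivalence of operads
\[
 \bE(T)^\wedge\longrightarrow\big(\bE(T\oplus W)^\wedge\big)^{hG},
\]
which is natural for linear isomorphisms of $T$.
\end{prop}

\begin{proof}
The map exists, and is natural, because $\bE(-)^\wedge$ is a functor. By \S\ref{reduced} we can test it in each arity. The space $\Conf_k(T\oplus W)$ is $G$-homotopy equivalent to its Fulton--MacPherson model, and hence to a finite $G$-CW complex. Its fixed set is $\Conf_k(T)$ since $W^G=0$. So Theorem \ref{sullivan} applies.
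\end{proof}

\subsection{The comparison theorem}

\begin{df}
Let $U$ and $T$ be vector bundles of ranks $m$ and $t$ over a CW complex $B$. We define $\gamma$ as the composite
\begin{align}
\Emb_{B\times BG}(U,T\oplus W)
 &\longrightarrow\Gamma\big(B\times BG;\Map(\bE(U_b),\bE(T_b\oplus W))\big)\label{g1}\\
 &\longrightarrow\Gamma\big(B\times BG;\Map(\bE(U_b),\bE(T_b\oplus W)^\wedge)\big)\label{g2}\\
 &\ \simeq\ \Gamma\big(B;\Map(\bE(U_b),\bE(T_b)^\wedge)\big).\label{g3}
\end{align}
To obtain \eqref{g3}, first take sections over $BG$. The source $\bE(U_b)$ is constant along $BG$, so this limit moves into the target, where Proposition \ref{fixed} computes it.
\end{df}

By construction $\gamma$ is compatible with enlarging $W$.

\begin{thm}\label{compthm}
Suppose that $n=t+\dim W\geq\max(5,2m+1)$ and $\mathrm{cd}(B)\leq d$. Then all fibres of $\gamma$ are $(n-m-2-d)$-connected. When $B$ is a point, the fibres of
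\[
 \gamma:\Emb_{BG}(\R^m,\R^t\oplus W)\longrightarrow\Map(E_m,E_t^\wedge)
\]
are moreover $p$-invertible. This map is therefore bijective on components, and an isomorphism on fundamental groups and on $\F_p$-homology.
\end{thm}

\begin{proof}
The map \eqref{g1} is an equivalence by Corollary \ref{stiefel}. A fibre of \eqref{g2} is the space of sections of a fibration over $B\times BG$ whose fibres are fibres of $\Map(E_m,E_n)\to\Map(E_m,E_n^\wedge)$. By Proposition \ref{fracture}(b) the latter are $p$-invertible and $(n-m-2)$-connected, where $n-m-2\geq1$. Since $\mathrm{cd}(B\times BG)\leq d$, Lemma \ref{sections} gives both claims.
\end{proof}

\begin{cor}\label{stable}
If $W\neq0$, then for all $m$ and $t$
\[
 \colim_j\Emb_{BG}(\R^m,\R^t\oplus W^{\oplus j})\simeq\Map(E_m,E_t^\wedge).
\]
\end{cor}

\begin{proof}
The connectivity in Theorem \ref{compthm} tends to infinity with $j$.
\end{proof}

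\subsection{Automorphisms}

For $t\geq3$ the spaces $E_t(k)$ are simply connected and of finite type. For $t=2$ they are classifying spaces of the pure braid groups $P_k$, and
\begin{equation}\label{aspherical}
 E_2(k)^\wedge\simeq K(P_k^{(p)},1).
\end{equation}
This is a well known consequence of the Fadell--Neuwirth fibrations; see \cite{H2,BH}.

For $t\geq2$, an operad map $\varphi:E_t\to E_t^\wedge$ gives a map $S^{t-1}\to(S^{t-1})^\wedge$ in arity two. We write $\lambda(\varphi)\in\Z_p$ for its degree.

\begin{lem}\label{endaut}
Restriction $\Map(E_t^\wedge,E_t^\wedge)\to\Map(E_t,E_t^\wedge)$ is an equivalence, and every endomorphism of $E_t^\wedge$ is an equivalence.
\end{lem}

\begin{proof}
For $t=1$ we have $E_1^\wedge\simeq E_1$, and an equivariant self-map of $E_1(k)\simeq\Sigma_k$ is a bijection. So let $t\geq2$.

By \S\ref{reduced}, the first claim follows if $\Map(X^\wedge,Y^\wedge)\to\Map(X,Y^\wedge)$ is an equivalence whenever $X$ and $Y$ are finite products of spaces $E_t(k)$. For $t\geq3$ this is the universal property of the completion of a simply connected space. For $t=2$ it follows from \eqref{aspherical} and Serre's theorem.

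For the second claim we adapt the proof of \cite[Theorem B]{HKK}. Let $\{R_sX\}$ be the Bousfield--Kan tower of a space $X$, with limit $X^\wedge$. It satisfies $\colim_sH^*(R_sX;\F_p)=H^*(X;\F_p)$ \cite[III.6]{BK}. Hence $\varphi:E_t\to E_t^\wedge$ induces ring endomorphisms $\varphi^*$ of the $H^*(E_t(k);\F_p)$, compatible with the forgetful maps. These rings are generated by classes pulled back from arity two, and $\varphi^*$ multiplies each such generator by $\lambda(\varphi)$.

Suppose that $p$ divides $\lambda(\varphi)$. Take $X=\Conf_p(\R^t)$, with $C=\Z/p$ permuting the points cyclically. The Serre spectral sequence of $X_{hC}\to BC$ is the colimit of those of $(R_sX)_{hC}\to BC$, so $\varphi$ acts on it. The action is the identity on the bottom row and zero on all other rows. No differential can therefore hit the bottom row, and $H^*(BC;\F_p)$ injects into $H^*(X_{hC};\F_p)$. This is impossible, because $X_{hC}\simeq X/C$ is a finite-dimensional manifold.

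Thus $\lambda(\varphi)$ is a unit and $\varphi^*$ is bijective. For $t\geq3$ this makes the extension of $\varphi$ to $E_t(k)^\wedge$ an equivalence. For $t=2$, the induced endomorphism of $P_k^{(p)}$ is bijective on the Frattini quotient. It is then surjective, and a surjective endomorphism of a finitely generated pro-$p$ group is an automorphism.
\end{proof}

\begin{df}\label{product}
Let $W'$ be a second representation without nonzero fixed vectors. The \emph{composite} of embeddings $e:\R^t\to\R^t\oplus W$ and $e':\R^t\to\R^t\oplus W'$ over $BG$ is
\[
 e'*e:=(e'\times\mathrm{id}_W)\circ e:\ \R^t\longrightarrow\R^t\oplus W'\oplus W.
\]
\end{df}

\begin{thm}\label{autthm}
For every $t\geq1$ and $W\neq0$, the map $\gamma$ induces an equivalence
\[
 \colim_j\Emb_{BG}(\R^t,\R^t\oplus W^{\oplus j})\simeq\Aut(E_t^\wedge).
\]
Moreover $\gamma(e'*e)=\gamma(e')\gamma(e)$ in $\pi_0\Aut(E_t^\wedge)$.
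\end{thm}

\begin{proof}
The equivalence follows from Corollary \ref{stable} and Lemma \ref{endaut}.

Put $\Phi(V)=(\bE(V)^\wedge)^{hG}$. This is functorial for embeddings over $BG$. Proposition \ref{fixed} identifies each $\Phi(\R^t\oplus W)$ with $E_t^\wedge$, including the case $W=0$. Under these identifications $\gamma(e)=\Phi(e)$, and the linear inclusions which enlarge $W$ induce the identity. The restriction of $e'\times\mathrm{id}_W$ to $\R^t$ is $e'$ followed by such an inclusion. Hence $\Phi(e'\times\mathrm{id}_W)=\Phi(e')$, and $\Phi(e'*e)=\Phi(e')\Phi(e)$.
\end{proof}

\section{The Grothendieck--Teichm\"uller group as a group of embeddings}\label{secGT}

\subsection{Parenthesized braids}\label{pab}

Let $\PaB$ be the operad in groupoids of parenthesized braids, taken without constants \cite{Fr}. Its objects form the free operad on one binary operation $\mu$, the automorphism groups in arity $k$ are the $P_k$, and its nerve is $E_2$ without constants. A morphism out of $\PaB$ is determined by the images of $\mu$, the braiding and the associator. These are subject only to the pentagon and hexagon relations \cite[Theorem I.6.2.4]{Fr}. Completing the automorphism groups gives an operad $\PaB^{(p)}$.

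\begin{df}[\cite{Dr}; see also \cite{BH}]
The group $\GT_p$ consists of the automorphisms of $\PaB^{(p)}$ which fix all objects. It is topologized by the images of the braiding and the associator.
\end{df}

These images are recorded by Drinfeld's pairs $(\lambda,f)$. Here the full twist in $P_2$ is raised to the power $\lambda\in\Z_p^\times$, and the associator is multiplied by $f\in P_3^{(p)}$. There is a continuous homomorphism
\begin{equation}\label{galois}
 \Gal(\overline\Q/\Q)\longrightarrow\GT_p
\end{equation}
whose composite with $\lambda$ is the cyclotomic character \cite{Dr,Ih}. In particular $\lambda:\GT_p\to\Z_p^\times$ is onto.

The next statement is essentially Horel's theorem \cite{H1,H2}. We give the short argument for the form we need, since it is used again in \S\ref{lens}.

\begin{prop}\label{horel}
We have $\pi_0\Aut(E_2^\wedge)\cong\GT_p$. Each component is a $K(\Z_p,1)$, and evaluation at a binary operation identifies its fundamental group with $P_2^{(p)}$.
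\end{prop}

\begin{proof}
By Lemma \ref{endaut} we have to compute $\Map(E_2,E_2^\wedge)$. For a reduced target, the space of maps out of $E_2$ does not change when constants are discarded \cite[\S2.3]{HKK}. By \eqref{aspherical} we are then dealing with the derived maps $\PaB\to\PaB^{(p)}$ of operads in groupoids.

In the model category of these operads \cite{H1}, every object is fibrant. An operad whose operad of objects is free is cofibrant, because trivial fibrations are surjective on objects and fully faithful. So our space is the nerve of the groupoid of strict morphisms $\PaB\to\PaB^{(p)}$ and operadic natural isomorphisms.

By freeness, every morphism is isomorphic to one which fixes $\mu$, and hence all objects. By Lemma \ref{endaut} such morphisms are exactly the elements of $\GT_p$. A natural isomorphism $\eta$ between two of them is determined by $\eta_\mu=z_2^s$, where $s\in\Z_p$ and $z_k\in P_k$ is the full twist. Since $z_a\circ_iz_b=z_{a+b-1}$, we get
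\begin{equation}\label{central}
 \eta_w=z_k^s\quad\text{for every object $w$ of arity $k$.}
\end{equation}
These elements commute with all morphisms of $\PaB^{(p)}$. So the two morphisms coincide, and conversely every $s\in\Z_p$ gives an automorphism.
\end{proof}

\subsection{The classification}

From now on $V=\R^2\oplus W$ with $\dim W\geq3$. An embedding $e:\R^2\to V$ over $BG$ has a fibrewise \emph{Gauss map}
\[
 S^1\longrightarrow S(V),\qquad x\longmapsto\frac{e(x)-e(-x)}{|e(x)-e(-x)|}.
\]
It gives a map $S^1\to(S(V)^\wedge)^{hG}\simeq(S^1)^\wedge$, whose degree $\deg(e)\in\Z_p$ we call the \emph{Gauss degree}.

\begin{thm}\label{gtthm}
The map $\gamma$ induces a bijection
\[
 \pi_0\Emb_{BG}(\R^2,\R^2\oplus W)\longrightarrow\GT_p,
\]
compatible with enlarging $W$. It has the following properties.
\begin{itemize}
\item[(a)] $\gamma(e'*e)=\gamma(e')\gamma(e)$ and $\lambda(\gamma(e))=\deg(e)$.
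\item[(b)] Each component of the embedding space has fundamental group $\Z_p$ and the $\F_p$-homology of a circle.
\item[(c)] Exactly two classes contain fibrewise smooth embeddings. They are the classes of the standard inclusion and of its composite with a reflection of $\R^2$.
\end{itemize}
\end{thm}

\begin{proof}
Apply Theorem \ref{compthm} with $m=t=2$ and $n\geq5$. Together with Lemma \ref{endaut} and Proposition \ref{horel}, it gives the bijection and (b).

The first formula in (a) is part of Theorem \ref{autthm}. The second holds because the Gauss map is the arity two part of $\bE(e)$.

For (c), let $Y$ be the Stiefel manifold of orthonormal $2$-frames in $V$. The linear isometric embeddings over $BG$ form the space $Y^{hG}$. The manifold $Y$ is $2$-connected, so Lemmas \ref{fibrecomp} and \ref{sections} show that $Y^{hG}\to(Y^\wedge)^{hG}$ is bijective on components. By Theorem \ref{sullivan} the target is $(Y^G)^\wedge=O(2)^\wedge$, which has two components. The two corresponding embeddings have Gauss degrees $1$ and $-1$, so they are not topologically isotopic.
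\end{proof}

\begin{rmk}
A $G$-equivariant embedding $\R^2\to V$ lands in $\R^2$, and there are only two isotopy classes of embeddings of the plane in itself. So the group $\GT_p$ measures the failure of the Sullivan conjecture for the $G$-space $\Emb(\R^2,V)$.
\end{rmk}

\begin{rmk}
Write $e_\sigma$ for the isotopy class attached to $\sigma\in\Gal(\overline\Q/\Q)$ by \eqref{galois}. Then $e_\sigma=e_\tau$ exactly when $\sigma$ and $\tau$ agree on the fixed field $\Omega_p$ of the kernel of \eqref{galois}. The Gauss degree sees only the subfield $\Q(\mu_{p^\infty})$. The remaining part is very large. By \cite{HM,Br}, the graded Lie algebra of the Galois action on the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$, which factors through $\GT_p$, is rationally free on one generator in each odd weight $\geq3$.
\end{rmk}

\subsection{Finite skeleta}\label{lens}

We give $\pi_0\Emb_{BG}(\R^2,V)$ the \emph{skeletal topology}. A basic neighbourhood of a class consists of all classes with the same image in $\pi_0\Emb_{B_r}(\R^2,V)$, for a fixed $r$.

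\begin{thm}\label{lensthm}
The bijection of Theorem \ref{gtthm} is a homeomorphism from the skeletal topology to the profinite topology of $\GT_p$.
\end{thm}

\begin{proof}
The space $\Emb(\R^2,V)$ is $2$-connected and of finite type, by Corollary \ref{stiefel} and Proposition \ref{fracture}(a). By Lemma \ref{skeleta} the skeletal topology is then that of an inverse limit of finite sets, so it is compact. It suffices to prove that $\gamma$ is continuous.

Consider the tower of operads $Q_r=\Gamma(B_r;\bE(V)^\wedge)$, whose limit is $E_2^\wedge$. Discard constants, choose strict models, and pass to fundamental groupoids $\Pi Q_r$. The operad $\PaB^{(p)}$ is cofibrant, so we obtain compatible strict morphisms
\[
 \rho_r:\PaB^{(p)}\longrightarrow\Pi Q_r.
\]
The spaces $\Conf_k(V)^\wedge$ are $2$-connected, and their homotopy groups are finitely generated over $\Z_p$. Let $K_r(k)$ be the kernel of $P_k^{(p)}\to\pi_1Q_r(k)$. By Lemma \ref{skeleta} these kernels have finite index and trivial intersection over $r$. By Serre's theorem they are open. By compactness they form a basis of neighbourhoods of $1$ in $P_k^{(p)}$.

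Fix $r$. Again by Lemma \ref{skeleta}, there is $r'\geq r$ such that $\pi_1Q_{r'}(2)$ and $P_2^{(p)}$ have the same image in $\pi_1Q_r(2)$. Suppose that $e$ and $e'$ are isotopic over $B_{r'}$, and put $g=\gamma(e)$ and $g'=\gamma(e')$. The two induced maps $E_2\to Q_{r'}$ are homotopic. So there is an operadic natural isomorphism between the morphisms $\rho_{r'}g$ and $\rho_{r'}g'$ from $\PaB$ to $\Pi Q_{r'}$.

Let $\eta$ be its image in $\Pi Q_r$. By the choice of $r'$ we have $\eta_\mu=\rho_r(z_2^s)$ for some $s\in\Z_p$. As in \eqref{central}, it follows that $\eta_w=\rho_r(z_k^s)$ for all objects $w$ of arity $k$. These elements commute with the image of $\rho_r$, whence $\rho_rg=\rho_rg'$ on $\PaB$. So $g$ and $g'$ agree on the braiding modulo $K_r(2)$, and on the associator modulo $K_r(3)$. This is the required continuity.
\end{proof}

\begin{cor}
Let $G=\Z/p$.
\begin{itemize}
\item[(a)] For every number field $K\subset\Omega_p$ there is a finite-dimensional lens space such that, if $e_\sigma$ and $e_\tau$ are isotopic over it, then $\sigma|_K=\tau|_K$.
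\item[(b)] Over each finite-dimensional lens space, the class of $e_\sigma$ depends only on the restriction of $\sigma$ to some number field.
\item[(c)] An embedding over $BG$ which lies in neither of the two smooth classes is not isotopic to a smooth embedding over some finite-dimensional lens space.
\end{itemize}
\end{cor}

\begin{proof}
Parts (a) and (b) express the uniform continuity of $\gamma$ and of its inverse. For (c), suppose that $e$ is isotopic to a linear embedding over every $B_r$. Consider the classes of linear embeddings over $B_r$ which extend linearly to $B_{r+1}$ and are topologically isotopic to $e$ over $B_r$. These sets are nonempty. They are finite by Lemma \ref{skeleta}, applied to the Stiefel manifold. So their inverse limit is nonempty, and an element of it is represented by a linear embedding over $BG$. This embedding is isotopic to $e$ over every skeleton, and hence over $BG$.
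\end{proof}

\section{An unstable Adams conjecture for embeddings}\label{secAdams}

Sullivan used Galois symmetry to show that the sphere bundle of a vector bundle and those of its conjugates under Adams operations are fibre homotopy equivalent after completion \cite{Su}. For line bundles our theorem turns these equivalences into actual embeddings.

\begin{thm}\label{adamsthm}
Let $L$ and $L'$ be complex line bundles over a connected CW complex $B$ with $\mathrm{cd}(B)\leq d$, and let $\dim W\geq\max(3,d+1)$. Then $L$ embeds topologically in $L'\oplus W$ over $B\times BG$ if and only if
\[
 c_1(L')=\lambda\,c_1(L)\quad\text{in }H^2(B;\Z_p)
\]
for some $\lambda\in\Z_p^\times$. If there is a real linear embedding, the equation holds with $\lambda=\pm1$.
\end{thm}

\begin{proof}
By Theorem \ref{compthm} the fibres of $\gamma$ are $(\dim W-2-d)$-connected, and so they are not empty. By Lemma \ref{endaut}, an embedding therefore exists if and only if the families of operads $\bE(L_b)^\wedge$ and $\bE(L'_b)^\wedge$ over $B$ are equivalent. This means that their classifying maps $B\to B\Aut(E_2^\wedge)$ are freely homotopic.

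By Proposition \ref{horel}, the universal cover of $B\Aut(E_2^\wedge)$ is a $K(\Z_p,2)$ with deck group $\GT_p$, and its second homotopy group is detected in arity two. Looking at arity two shows two things. First, $g\in\GT_p$ acts on this group as multiplication by $\lambda(g)$. Second, a full rotation of the plane represents the generator $z_2$, so the lift $BSO(2)\to K(\Z_p,2)$ is the class $c_1$.

The two classifying maps thus lift to $c_1(L)$ and $c_1(L')$. Since $B$ is connected, they are freely homotopic exactly when these lifts agree, up to homotopy, after a deck transformation. As $\lambda:\GT_p\to\Z_p^\times$ is onto, this is the stated condition.

For a given embedding, the deck transformation is the invariant $\gamma$ of its restriction to $\{b\}\times BG$. If the embedding is linear, this has $\lambda=\pm1$ by Theorem \ref{gtthm}(c).
\end{proof}

\subsection{Examples}

Take $p=2$, $B=\mathbb{CP}^1$, and let $\ell$ be the tautological line bundle on $\mathbb{RP}^\infty$. Over $\mathbb{CP}^1\times\mathbb{RP}^\infty$, the bundle $\mathcal O(1)$ embeds topologically in $\mathcal O(a)\oplus\ell^{\oplus3}$ exactly when $a$ is odd. It embeds linearly exactly when $a=\pm1$.

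Take $p=5$ and $B=B\Z/5$, so that $d=0$. Let $\chi$ be a faithful complex character of $\Z/5$, and let $\dim W\geq3$. Then $\chi^2$ embeds topologically in $\chi\oplus W$ over $B(\Z/5\times G)$, but it does not embed linearly.

\section{Comments and open questions}\label{secfurther}

\subsection{Deligne's conjecture}

The group $\GT_p$ acts up to homotopy on the mod $p$ chains of $E_2$ \cite{BH}, and so on the equivalent operad of cellular chains of spineless cacti \cite{K}. Thus an embedding $e:\R^2\to\R^2\oplus W$ over $BG$ twists the $E_2$-structure on the Hochschild cochains of every $\F_p$-algebra. On cohomology the twist keeps the cup product and multiplies the Gerstenhaber bracket by the Gauss degree of $e$. By Theorem \ref{gtthm}, every twist by $\GT_p$ has this geometric origin.

\subsection{Limits of the method}

The argument works at one prime at a time, and it does not reach the full profinite group $\widehat{\GT}$. It is also not constructive: we have no formula for a non-smoothable embedding. The condition $n\geq2m+1$ enters only through Corollary \ref{stiefel}. Theorem \ref{compthm} holds for every pair with $n-m\geq3$ for which the map in that corollary is an equivalence.

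Finally, the functor $\Phi$ from the proof of Theorem \ref{autthm} also defines a homomorphism from the group of fibrewise homeomorphisms of $\R^2\oplus W$ over $BG$ to $\GT_p$. We have not determined its image.

\begin{quest}
Which elements of $\GT_p$ are induced by fibrewise homeomorphisms? Equivalently, which of the embeddings of Theorem \ref{gtthm} extend, up to isotopy, to a homeomorphism of the bundle $\R^2\oplus W$?
\end{quest}

\appendix
\section{Appendix: Obstruction-theoretic details}

\subsection{Sections with $p$-invertible fibres}

\begin{lem}\label{sections}
Let $\mathrm{cd}(Z,A)\leq d$. Let $Y\to Z$ be a fibration with $c$-connected $p$-invertible fibres, and fix a section over $A$. Then the space $\Gamma$ of its extensions to $Z$ is $(c-d)$-connected. If $c-d\geq1$, then $\Gamma$ is $p$-invertible.
\end{lem}

\begin{proof}
There is nothing to prove unless $c-d\geq-1$. Let $Y_j\to Z$, for $j\geq c$, be the fibrewise Postnikov tower, and let $\Gamma^j$ be the corresponding spaces of extensions. Then $\Gamma^c$ is contractible and $\Gamma=\lim_j\Gamma^j$. The fibres are simply connected, so their homotopy groups form local systems $\pi_j$ of $\Z[1/p]$-modules on $Z$.

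Let $j>c$. The obstruction to lifting a point of $\Gamma^{j-1}$ to $\Gamma^j$ lies in $H^{j+1}(Z,A;\pi_j)$. This group is zero because $j+1>d$. The space of lifts has $i$-th homotopy group $H^{j-i}(Z,A;\pi_j)$. It is therefore $(j-d-1)$-connected, and it is $p$-invertible if $j-d-1\geq1$.

Both claims now follow for each $\Gamma^j$ by induction. They pass to the limit because the connectivity of the layers tends to infinity.
\end{proof}

\subsection{Sections over the skeleta of $BG$}

\begin{lem}\label{skeleta}
Consider a fibration over $BG$ with $2$-connected fibre $F$, whose homotopy groups are finitely generated over $\Z$ or over $\Z_p$. Let $\Gamma$ and $\Gamma_r$ be the spaces of sections over $BG$ and over $B_r$. Then, for any base point:
\begin{itemize}
\item[(a)] the image of $\pi_i\Gamma_{r+1}\to\pi_i\Gamma_r$ is finite for $i=0,1,2$;
\item[(b)] $\pi_i\Gamma=\lim_r\pi_i\Gamma_r$ for $i=0,1$;
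\item[(c)] for $i=0,1$ and fixed $r$, the images of $\pi_i\Gamma$ and of $\pi_i\Gamma_{r'}$ in $\pi_i\Gamma_r$ agree for all large $r'$.
\end{itemize}
\end{lem}

\begin{proof}
For $s\geq1$ the groups $H^s(G;\pi_jF)$ are finitely generated modules killed by $|G|$, so they are finite.

We first prove (a) for $i=0$. All sections are homotopic over $B_0$. Let $1\leq s\leq r$ and fix a section $\sigma$ over $B_{r+1}$. A second such section, together with a homotopy to $\sigma$ over $B_{s-1}$, has a difference cochain in $C^s(BG;\pi_sF)$. This is a cocycle, because both sections extend over $B_{s+1}$. Sections with cohomologous difference cocycles are homotopic over $B_s$. By induction on $s$, the image in (a) has at most $\prod_{s=1}^r|H^s(G;\pi_sF)|$ elements.

For $i=1,2$, apply the same argument to the fibrewise $i$-fold loop space at the base section. Its fibre $\Omega^iF$ is connected and simple.

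By (a), the towers $\{\pi_i\Gamma_r\}$ satisfy the Mittag-Leffler condition for $i\leq2$. So the $\lim^1$ terms in the Milnor sequences \cite[IX.3]{BK} for $\pi_0$ and $\pi_1$ are trivial, which gives (b). In a Mittag-Leffler tower the stable image is the image of the limit, which gives (c).
\end{proof}

\end{document}
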